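\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\tO}{\widetilde O}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}

\title{A Deterministic Reduction from Canonical Cut Hierarchy to Max-Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the canonical cut hierarchy of a graph or hypergraph with polynomially bounded capacities by a deterministic reduction to maximum flows of near-linear total size. The resulting algorithm runs in almost-linear time. This bound was previously known only for graphs and only with randomization. Strength, fractional arboricity and the principal partition sequence follow within the same time. The method also gives a deterministic almost-linear time algorithm for global minimum cut in weighted directed graphs.
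\end{abstract}

\section{Introduction}
The strength of a graph measures how many spanning trees fit into it, and its arboricity measures how many forests are needed to cover it. Both can be read from one tree, the canonical cut hierarchy. Chandrasekaran and Sagar \cite{CS26} recently computed this tree in randomized almost-linear time by a reduction to maximum flow. Their algorithm repeatedly samples spanning trees and has a small probability of returning a wrong answer. We give a deterministic reduction whose size is the same up to polylogarithmic factors, and which also applies to hypergraphs.

Let $G=(V,E,c:E\to\mathbb Z_{>0})$ be a hypergraph with $n\ge2$ vertices and \emph{size} $p:=n+\sum_{e\in E}|e|$. Hyperedges have at least two vertices and may be parallel. For a graph with $m$ edges, $p=n+2m$. Let $E[S]$ be the set of hyperedges contained in $S$, and let $G[S]:=(S,E[S],c)$. For a partition $\Pi$ of $V$, let $\delta(\Pi)$ be the set of hyperedges that meet at least two parts. The \emph{strength} of $G$ is
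\[
 \beta(G):=\min_{|\Pi|\ge2}\frac{c(\delta(\Pi))}{|\Pi|-1}.
\]
Exactly one minimizer has the largest number of parts. The \emph{canonical cut hierarchy} is the rooted tree with root $V$ in which a node $S$ with $|S|\ge2$ has label $\beta(G[S])$ and has as children the parts of this minimizer for $G[S]$. Only child pointers and labels are stored, which takes $O(n)$ space.

The associated \emph{Lagrangian problem} for a parameter $\lambda\ge0$ is to minimize
\[
 \Phi_{G,\lambda}(\Pi):=c(\delta(\Pi))-\lambda(|\Pi|-1)
\]
over all partitions of $V$. It has a unique finest minimizer $\Pi_G(\lambda)$. As $\lambda$ grows, these minimizers form the \emph{principal partition sequence} \cite{Nar91}, which the hierarchy encodes.

\subsection{Previous Work}
\paragraph{Deterministic algorithms.}
Cunningham \cite{Cun85} computed strength using network flows. Barahona \cite{Bar92} solved the Lagrangian problem with $n$ maximum flows, and Kolmogorov \cite{Kol10} found the principal partition sequence with $n$ parametric flows. Ba\"iou and Barahona \cite{BB21} gave flow-based algorithms for hypergraphs, where separating the partition inequalities takes $n$ minimum cuts. For unweighted multigraphs, Gholami et al.\ \cite{GHJ26} recently found the integer arboricity and an optimal partition into forests in deterministic almost-linear time. They maintain the forests explicitly, so an edge of capacity $c_e$ would count as $c_e$ edges.

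\paragraph{Randomized algorithms.}
Cen et al.\ \cite{CFLLP25} computed the hierarchy of a graph in $nm^{1+o(1)}$ time and reduced arboricity to directed global minimum cut. Fleischmann, Li, Saranurak and Wang \cite{FLSW26} solved the latter problem in randomized almost-linear time by iteratively sampling arborescences. The classical deterministic bound for it is $\tO(mn)$ \cite{HO94}. Their sampling method is the basis of \cite{CS26} and of the almost-linear time algorithms for packing trees and arborescences in unit-capacity graphs in \cite{FSWZ26}.

\subsection{Our Results}
An algorithm has \emph{cost} $T$ if its maximum-flow calls are on networks with $O(T)$ arcs in total and it performs $O(T)$ other arithmetic operations. In all our algorithms, the capacities in these calls are integers bounded by a fixed polynomial in the size of the input and its largest integer. The notation $\tO$ hides factors polylogarithmic in the size of the input, and no dependence on capacities.

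\begin{theorem}\label{thm:cch}
Let $G$ be a hypergraph of size $p$, let $W:=c(E)$, and let $L:=1+\lceil\log_2((W+1)(n-1)^2)\rceil$. A deterministic algorithm computes the canonical cut hierarchy of $G$ at cost $\tO(pL)$. If the capacities are polynomially bounded in $p$, it runs in $p^{1+o(1)}$ time.
\end{theorem}

The time bound uses the deterministic algorithm of \cite{BCK23}, which finds an integral maximum flow on $a$ arcs with integer capacities at most $U\ge2$ in $a^{1+o(1)}\log U$ time. The root label of the hierarchy is the strength, and the largest label is the fractional arboricity $\max_{|S|\ge2}c(E[S])/(|S|-1)$. Hence all the graph parameters obtained in \cite{CS26}, including both tree packing numbers, can be computed in deterministic almost-linear time.

Theorem~\ref{thm:cch} follows from an algorithm for the Lagrangian problem.

\begin{theorem}\label{thm:lag}
Given a hypergraph $G$ of size $p$ and a rational $\lambda\ge0$, a deterministic algorithm computes $\Pi_G(\lambda)$ at cost $\tO(p)$.
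\end{theorem}

The same tools derandomize the main theorem of \cite{FLSW26}.

\begin{theorem}\label{thm:dir}
Given a directed graph with $n$ vertices, $m\ge n$ arcs and positive integer capacities, a deterministic algorithm computes a global minimum cut at cost $\tO(m)$. For polynomially bounded capacities it runs in $m^{1+o(1)}$ time.
\end{theorem}

A deterministic near-linear time maximum-flow algorithm would make all three running times near-linear. Our polylogarithmic factors are much larger than those of \cite{CS26}. We bound the total size of the flow calls, as \cite{FLSW26} does, and not their number. The factor $L$ also appears in \cite{CS26}, and we do not remove it.

\subsection{Technical Overview and AI Disclosure}
We do not derandomize tree sampling. We replace it by a statement about directed networks in which a root can send $\lambda$ units of flow to any one vertex. In such a network, a demand of total size $M$ can be met entirely from the root and $\tO(M/\lambda)$ additional sources, which we call \emph{hubs}.

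\paragraph{Hubs make exact cuts local.}
Take hubs $X_j$ for a demand of $\lambda/2^j$ per arc. There are $\tO(m/2^j)$ of them, and a cut of capacity $O(\lambda)$ that avoids $X_{j+1}$ has volume $O(2^j)$. Every cut meets some $X_j$ and avoids $X_{j+1}$. So it suffices, for each $j$, to solve $\tO(m/2^j)$ cut problems of volume $O(2^j)$.

\paragraph{Finding hubs.}
We maintain classes of vertices that are connected to one another by circulations. We also build $O(\log m)$ ordered partitions, which let us push a demand against the direction of the arcs until it rests on classes that each hold at least $\lambda$. Each partition is built by pushing a demand through the earlier ones, and then either merging the loaded classes or finding a sparse cut. Pushing never uses the circulations. Their congestion therefore adds up over the levels instead of multiplying. Only at the end do we use them to gather the demand on a few vertices.

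\paragraph{From cuts to partitions.}
For the Lagrangian problem we give each vertex a budget and lower the budgets until none can be lowered further. A step that uses at most half of the remaining slack can be carried out exactly with local cut problems. If the slack is shared fairly among the vertices, $O(\log^2p)$ steps suffice.

\paragraph{Comparison to known techniques.}
The divide-and-conquer in Lemma~\ref{lem:regions} is Quanrud's shrink-wrapping \cite{Qua25}. He makes the network well conditioned by adding artificial arcs, which gives an approximation. Hubs provide this conditioning without changing any cut. Gholami et al.\ \cite{GHJ26} use a related idea: they delete a few vertices to destroy all dense sets, and find those vertices from explicit forests. Our levels are modelled on directed expander hierarchies \cite{BBST24,JLSW25}, but we never compute or certify an expander. Lemma~\ref{lem:circ} adapts the entropy analysis of the cut-matching game \cite{KKOV07}, and Lemma~\ref{lem:gather} uses the argument behind isolating cuts \cite{LP20}. The greedy step in Section~\ref{sec:exact} is the classical one for Dilworth truncation \cite{Cun85,Bar92}, and our fair shares approximate Fujishige's lexicographically optimal base \cite{Fuj80}. The perturbation in Section~\ref{sec:lag} and the recursion in Section~\ref{sec:cch} are those of \cite{CS26}. We reprove them for hypergraphs.

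\paragraph{AI Disclosure.}
This paper, including its proofs, was produced by an AI system.

\subsection{Preliminaries}
A \emph{rooted network} has a vertex set $V$, a root $r\notin V$, and $m$ arcs with nonnegative integer capacities $c$. It has no loops and no arcs into $r$. For $S\subseteq V$, let $f(S)$ be the capacity of the arcs entering $S$. This function is submodular. Let $c(A,B)$ be the capacity of the arcs from $A$ to $B$, and let $\vol(S)$ be the number of arcs with head in $S$. The network is \emph{$\lambda$-connected}, for $\lambda>0$, if $f(S)\ge\lambda$ for all nonempty $S\subseteq V$. In that case $\vol(S)\ge|S|$, and so $m\ge n:=|V|$.

For a vector $x$ we write $x(S):=\sum_{v\in S}x(v)$. A \emph{subpartition} is a family of disjoint nonempty sets. An arc is \emph{backward} for an ordered partition of $V$ if it goes from a later part to an earlier part. We use four standard facts.

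\begin{enumerate}
\item[(F1)] For $U\subseteq V$ and a vector $x$, one maximum flow on $O(\vol(U))$ arcs minimizes $f(S)-x(S)$ over $S\subseteq U$, optionally with a vertex forced into $S$. It also yields the unique inclusion-minimal minimizer. For any submodular $f$, this minimizer can only grow when $x$ increases coordinatewise.
\item[(F2)] Let $U\subseteq V$ carry an integral demand $\nu\ge0$ and integral or infinite supplies $a\ge0$, and regard all vertices outside $U$, including $r$, as unlimited sources. A flow within the capacities meets $\nu$ if and only if $\nu(S)\le a(S)+f(S)$ for all $S\subseteq U$. One maximum flow on $O(\vol(U))$ arcs finds an integral such flow.
\item[(F3)] A flow on $k$ arcs decomposes into cycles and at most $k$ weighted paths. The weights and the first and last arcs of the paths can be listed in $O(k\log k)$ time \cite{ST83}.
\item[(F4)] Given a weighted undirected graph on $k$ vertices and $\theta>0$, one can mark edges of total weight at most $\theta k$ so that every cut separating the ends of an unmarked edge has weight at least $\theta$. One maximum-adjacency scan does this in near-linear time \cite{NI92}.
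\end{enumerate}

\section{Hubs in a rooted network}\label{sec:hubs}
This section proves the following statement.

\begin{theorem}\label{thm:hubs}
There is $\Gamma=\log^{O(1)}m$ with the following property. Given a $\lambda$-connected rooted network and $\nu:V\to\mathbb Q_{\ge0}$, a deterministic algorithm of cost $\tO(m)$ finds $X\subseteq V$ such that
\[
 |X|\le\Gamma\,\nu(V)/\lambda
 \qquad\text{and}\qquad
 \nu(S)\le f(S)\ \text{ for all }S\subseteq V\setminus X.
\]
\end{theorem}

The case $n=1$ is trivial, so let $n\ge2$. Until the final proof in Section~\ref{sec:gather}, we assume that all capacities are at most $2m$ and that the network is $\tau$-connected, where $\tau:=m$. Set
\[
 \theta:=\tau/6400,\qquad
 \rho:=\lceil4\ln(2m)\rceil+1,\qquad
 \alpha:=1/(12800\rho).
\]
Let $\ell=O(\log m)$ be the least positive integer with $4\ell m^2\le2^{\ell-1}$.

We maintain a weighted digraph $Y$ on $V$, initially without arcs, and a partition of $V$ into \emph{classes}, initially singletons. Arcs are only added and classes are only merged. Let $\partial_Y(S)$ be the weight of the arcs of $Y$ with exactly one end in $S$. We keep the invariant
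\begin{equation}\label{eq:class}
 \partial_Y(S)\ge\theta\quad\text{whenever $S$ separates two vertices of one class.}
\end{equation}
A nonnegative vector $\nu$ is \emph{heavy} if every class $K$ has $\nu(K)=0$ or $\nu(K)\ge\tau$. Heaviness is preserved by adding heavy vectors and by merging classes.

\subsection{Pushing a demand}
\emph{Level $i$}, for $0\le i<\ell$, consists of an ordered partition $\cP_i$ of $V$, a set $T_i\subseteq V$, and a nonnegative integer vector $d_i$ that vanishes on $T_i$. Define $\sigma_0:=\infty$ and
\[
 \sigma_{i+1}(v):=d_i(v)+2\ell\cdot(\text{capacity of the backward arcs of $\cP_i$ with head $v$}).
\]
Level $i$ is \emph{valid} if, for every $P\in\cP_i$, the set $T_i\cap P$ lies in one class and
\begin{equation}\label{eq:valid}
 \sigma_i(S)\le d_i(S)+f(S)\qquad\text{for all }S\subseteq P\setminus T_i.
\end{equation}
Merging classes preserves validity. For level $0$ we take the singletons in any order, $T_0=V$ and $d_0=0$. This level is valid.

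\begin{lemma}\label{lem:push}
Suppose that levels $0,\dots,i-1$ are valid, where $i\le\ell$. Given $U\subseteq V$ and a nonnegative integer vector $\nu$ on $U$, we can compute at cost $\tO(\vol(U))$ a heavy integer vector $\nu'$ on $U$ such that $\nu'(U)\le\nu(U)$ and
\begin{equation}\label{eq:push}
 \nu(S)\le\nu'(S)+\sigma_i(S)+2\ell f(S)\qquad\text{for all }S\subseteq U.
\end{equation}
\end{lemma}

\begin{proof}
By induction on $i$, we construct a heavy $\nu'$, a vector $0\le x\le\sigma_i$ on $U$, and a flow $0\le g\le2i\,c$ supported on the arcs with head in $U$. All three are integral and satisfy
\begin{equation}\label{eq:balance}
 \nu(v)=\nu'(v)+x(v)+g(\text{arcs into }v)-g(\text{arcs out of }v)
 \qquad\text{for }v\in U.
\end{equation}
Summing \eqref{eq:balance} over $U$ and over $S$ gives the two claimed inequalities.

For $i=0$, take $x=\nu$, $\nu'=0$ and $g=0$. For $i\ge1$, process the nonempty sets $C=U\cap P$, for $P\in\cP_{i-1}$, from last to first. The demand at $v\in C$ is $\nu(v)$ plus the flow already placed on arcs from $v$ into later sets. Perform four steps on $C$.
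\begin{enumerate}
\item Apply the construction for $i-1$ to this demand on $C$. Add its heavy vector to $\nu'$ and its flow to $g$. Let $x_C\le\sigma_{i-1}$ be its remaining vector.
\item Meet $x_C$ by a flow of at most $c$, using sources outside $C$, unlimited supplies on $T_{i-1}\cap C$, and the supplies $d_{i-1}$ on $C$. This is possible by \eqref{eq:valid} and (F2). Add the flow to $g$, and add the amounts drawn from $d_{i-1}$ to $x$. Let $z$ be the vector of amounts drawn from $T_{i-1}\cap C$.
\item If $z(C)\ge\tau$, add $z$ to $\nu'$. It is heavy because $T_{i-1}\cap C$ lies in one class. Otherwise meet $z$ from outside $C$ by a flow of at most $c$, and add this flow to $g$. This is possible by $\tau$-connectivity and (F2).
\item For each backward arc of $\cP_{i-1}$ entering $C$, remove its flow from $g$ and add that amount to $x$ at its head.
\end{enumerate}
Equation \eqref{eq:balance} now holds on $C$. It continues to hold, because step 4 removes any flow later placed on an arc leaving $C$. An arc receives flow only when the set containing its head is processed, and it receives at most $2(i-1)+2$ times its capacity. Hence $g\le2i\,c$, and steps 2 and 4 give $x\le\sigma_i$.

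The recursion has depth at most $\ell$, and the sets $C$ at each depth are disjoint. This gives the cost bound.
\end{proof}

\subsection{Merging classes or finding a cut}
Let $\nu$ be a nonnegative integer vector on $U\subseteq V$ with total $M$, and let $\kappa$ be a positive integer. Call $S\subseteq U$ a \emph{sparse cut} if
\[
 \nu(S)\ge\alpha M,\qquad \nu(U\setminus S)\ge\alpha M,\qquad c(U\setminus S,S)\le M/\kappa.
\]
A weighted digraph is \emph{Eulerian} if every vertex has equal in-weight and out-weight.

\begin{lemma}\label{lem:circ}
Suppose that $M\ge\tau$ and that $U$ is colored red and blue, each color having $\nu$-weight at least $M/8$. At cost $\tO(\vol(U))$ we can find either a sparse cut or an Eulerian digraph $Y'$ on $U$ such that:
\begin{enumerate}
\item[(a)] $Y'$ has $O(\rho\vol(U))$ arcs, each joining a red and a blue vertex;
\item[(b)] its total weight is at least $M/3200$, and the in-weight of each $v$ is at most $\rho\nu(v)$;
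\item[(c)] $\partial_{Y'}(S)\le8\rho\kappa\,c(U\setminus S,S)$ for all $S\subseteq U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N:=\vol(U)$, and let $u$ be the power of two with $M/(32N)<u\le M/(16N)$. Since $M\ge N$, the number $16u$ is an integer. Put $\lfloor\nu(v)/u\rfloor$ \emph{tokens} at each $v\in U$. Each color receives at least $2N-|U|\ge N$ tokens, and we keep exactly $N$ of each color. Give the arcs inside $U$ the capacities $\hat c:=\lfloor\kappa c/u\rfloor$.

\emph{The algorithm.} We build a digraph on the tokens whose arcs are \emph{real} or \emph{fake}. Each round starts by finding a maximal family of arc-disjoint directed cycles of real arcs, by depth-first search. If the cycles contain at least $N/100$ arcs, we give each of these arcs weight $u$, identify tokens with their vertices, and return the result as $Y'$.

Otherwise, take a topological order of the real arcs outside the cycles. Let $A$ be the first $N$ tokens and $B$ the last $N$. The red tokens of $A$ are as numerous as the blue tokens of $B$, and the blue tokens of $A$ are as numerous as the red tokens of $B$. For each of these two pairs of sets, and in each direction, compute a maximum flow under $\hat c$ from one set $A'$ to the other set $B'$. Every token sends or receives at most one unit.

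Suppose that one of the four flows has value at most $|A'|-N/(400\rho)$, and let $S$ be the sink side of a minimum cut. The flow value is $\hat c(U\setminus S,S)$ plus the number of tokens of $A'$ inside $S$ plus the number of tokens of $B'$ outside $S$. Hence both $S$ and $U\setminus S$ contain at least $N/(400\rho)$ tokens, and so have $\nu$-weight at least $\alpha M$. Also $\hat c(U\setminus S,S)\le N$, so $c(U\setminus S,S)\le2Nu/\kappa\le M/\kappa$. We return the sparse cut $S$.

Otherwise (F3) turns each flow into a partial matching, which we add as real arcs. We complete it to a perfect matching from $A'$ to $B'$ by fewer than $N/(400\rho)$ fake arcs. This completes the round. Every token has gained one in-arc and one out-arc.

\emph{The number of rounds.} We show that $\rho$ rounds cannot all be completed. In any of the first $\rho$ rounds, an earlier arc from $B$ to $A$ is fake or lies on one of the cycles. There are fewer than $N/100$ arcs of each kind. The real and fake arcs together are Eulerian, so at most $N/25$ earlier arcs join $A$ and $B$.

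For the analysis, give each token $a$ a probability distribution $\pi_a$ on the tokens, initially concentrated at $a$. For each arc $(a,b)$ that a round adds from its set $A$ to its set $B$, replace both $\pi_a$ and $\pi_b$ by their average. These arcs form a perfect matching.

Consider the sets $A,B$ of the current round. The sum of $\pi_a(A)$ over all tokens always equals $N$. The sum $\sum_{b\in B}\pi_b(A)$ starts at zero. It changes only when a pair split by $(A,B)$ is averaged, and then by at most $1/2$. So it is at most $N/50$ when the current round begins. The $N$ pairs of the current round therefore satisfy
\[
 \sum_{(a,b)}\bigl(\pi_a(A)-\pi_b(A)\bigr)\ge\tfrac{24}{25}N.
\]
By Pinsker's inequality, averaging two distributions raises the sum of their entropies, in natural logarithms, by at least the square of their total variation distance. By Cauchy--Schwarz, the round raises the total entropy by at least $(24/25)^2N>N/2$. The total entropy is at most $2N\ln(2N)$. Hence at most $4\ln(2N)<\rho$ rounds are completed.

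\emph{Properties of $Y'$.} Each token has in-degree at most $\rho$, and $uN/100\ge M/3200$. This gives (a) and (b). The real arcs come from at most $4\rho$ flows, so at most $4\rho\,\hat c(U\setminus S,S)$ of them enter $S$. Since $Y'$ is Eulerian, (c) follows.
\end{proof}

\begin{lemma}\label{lem:merge}
Suppose that $\nu$ is heavy and $M>0$. At cost $\tO(\vol(U))$ we can find either a sparse cut or a class $K$ with $\nu(K)\ge7M/8$. The procedure adds $O(\rho\log n)$ digraphs from Lemma~\ref{lem:circ} to $Y$, and merges classes while preserving \eqref{eq:class}.
\end{lemma}

\begin{proof}
Repeat the following while no class has weight at least $7M/8$. Color the classes so that each color has weight at least $M/8$. To do this, make one class of weight at least $M/8$ red if there is one, and otherwise make classes red until their weight reaches $M/8$. Apply Lemma~\ref{lem:circ}, and stop if it returns a sparse cut.

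Otherwise add $Y'$ to $Y$. Contract the classes in $Y'$ and ignore directions. Only classes of positive $\nu$-weight meet an edge, and there are at most $M/\tau$ of them. So (F4) marks edges of total weight at most $\theta M/\tau=M/6400$. Merge the classes along all unmarked edges. A set $S$ with $\partial_Y(S)<\theta$ splits no old class. It therefore defines a cut of weight less than $\theta$ in the contracted graph, and separates no unmarked edge. Thus \eqref{eq:class} is preserved.

To bound the number of iterations, consider $\sum_K\nu(K)\ln(M/\nu(K))$, which lies in $[0,M\ln n]$. Let $a_K$ be the smaller of the red and blue weights in a new class $K$. Forming $K$ lowers this sum by at least $a_K\ln2$. By (a) and (b), the arcs of $Y'$ inside $K$ weigh at most $2\rho a_K$. The unmarked edges weigh at least $M/6400$ and lie inside new classes. Hence $\sum_Ka_K\ge M/(12800\rho)$, and there are $O(\rho\log n)$ iterations.
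\end{proof}

\subsection{Building the levels}
\begin{lemma}\label{lem:levels}
At cost $\tO(m)$ we can build valid levels $0,\dots,\ell-1$ with $\sigma_\ell(V)\le3\tau$. At the end, $Y$ has $\tO(m)$ arcs and $\partial_Y(S)\le\log^{O(1)}m\cdot f(S)$ for all $S\subseteq V$.
\end{lemma}

\begin{proof}
We have $\sigma_1(V)\le4\ell m^2$. For $i=1,\dots,\ell-1$ we build a valid level $i$ with
\begin{equation}\label{eq:halve}
 \sigma_{i+1}(V)\le\sigma_i(V)/2+n.
\end{equation}
It follows that $\sigma_i(V)\le4\ell m^2$ throughout, and that $\sigma_\ell(V)\le2n+1\le3\tau$.

Let $h=O(\log^2m)$ be the least positive integer with $(1-\alpha)^{h-1}\cdot16\ell^2hm^2<1$. Set $\Lambda:=4\ell h$ and $\kappa:=8\ell h\Lambda$. Run the following procedure on $(U,\nu)=(V,\Lambda\sigma_i)$.
\begin{enumerate}
\item Apply Lemma~\ref{lem:push} with levels $0,\dots,i-1$ to obtain $\nu'$. If $\nu'=0$, make $U$ a part of $\cP_i$, with $T_i\cap U=\emptyset$, and return.
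\item Apply Lemma~\ref{lem:merge} to $\nu'$. If it returns a class $K$, make $U$ a part of $\cP_i$, with $T_i\cap U=K\cap U$, and return.
\item Otherwise it returns a sparse cut $S$. Recurse on $S$ and on $U\setminus S$ with the restrictions of $\nu'$. Order the parts inside $S$ before those inside $U\setminus S$.
\end{enumerate}
For a part $U$ with final vector $\nu'$, set $d_i(v):=\lceil2\nu'(v)/\Lambda\rceil$ on $U\setminus T_i$.

Pushing does not increase the total demand, and each child call gets at most a $1-\alpha$ fraction of it. The initial demand is at most $16\ell^2hm^2$. By integrality, every chain of nested calls therefore has at most $h$ members.

\emph{Validity.} Let $P$ be a part with final vector $\nu'$, and let $S\subseteq P\setminus T_i$. Applying \eqref{eq:push} along the chain of calls leading to $P$ gives
\[
 \Lambda\sigma_i(S)\le\nu'(S)+h\,\sigma_i(S)+2\ell h\,f(S).
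\]
Since $\Lambda-h\ge\Lambda/2=2\ell h$, this implies \eqref{eq:valid}.

\emph{Decay.} The final vectors have total at most $\Lambda\sigma_i(V)$, and at most one eighth of each lies outside $T_i$. So $d_i(V)\le\sigma_i(V)/4+n$. Every backward arc of $\cP_i$ goes from $U\setminus S$ to $S$ in some execution of step 3. The demands at one recursion depth total at most $\Lambda\sigma_i(V)$. Hence the backward arcs have capacity at most $h\Lambda\sigma_i(V)/\kappa=\sigma_i(V)/(8\ell)$. These two bounds give \eqref{eq:halve}.

\emph{Cost and congestion.} The sets $U$ at one depth are disjoint. So each depth has cost $\tO(m)$ and adds $\tO(m)$ arcs to $Y$. By Lemma~\ref{lem:circ}(c), it adds $O(\rho^2\kappa\log n)f(S)$ to $\partial_Y(S)$. There are at most $\ell h$ depths over all levels.
\end{proof}

\subsection{Gathering the demand}\label{sec:gather}
\begin{lemma}\label{lem:gather}
Let $Y$ have $\tO(m)$ arcs and satisfy \eqref{eq:class}, and let $\nu'$ be a heavy integer vector. At cost $\tO(m)$ we can find $X\subseteq V$ with $|X|=O(\log m)\,\nu'(V)/\tau$ such that $\nu'(S)\le O(\log^2m)\,\partial_Y(S)$ for all $S\subseteq V\setminus X$.
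\end{lemma}

\begin{proof}
Regard $Y$ as undirected. Give the vertices distinct names of $b:=\lceil\log_2n\rceil$ bits. Let $Z$ start as the support of $\nu'$. It meets $k\le\nu'(V)/\tau$ classes.

While $|Z|>2k$, do the following. For each bit $t$, compute a maximum flow in $Y$ from the vertices of $Z$ whose bit $t$ is $0$ to those whose bit $t$ is $1$. Each vertex sends or receives at most $\theta$. Let $S_t$ be the sink side of a minimum cut. The flow value is $\partial_Y(S_t)+\theta w_t$, where $w_t$ counts the vertices of $Z$ whose membership in $S_t$ disagrees with their bit $t$.

Let $Z'$ consist of the vertices of $Z$ that never disagree, so $\sum_tw_t\ge|Z|-|Z'|$. For $v\in Z'$, let $A_v$ be the set of vertices whose memberships in $S_1,\dots,S_b$ spell the name of $v$. These sets are disjoint, and $A_v\cap Z'=\{v\}$. All but at most $k$ vertices $v\in Z'$ share a class with another vertex of $Z'$, and then $\partial_Y(A_v)\ge\theta$. An edge leaving some $A_v$ crosses some $S_t$, and it leaves at most two of the sets $A_v$. Thus $\sum_t\partial_Y(S_t)\ge\theta(|Z'|-k)/2$, and the flow values sum to at least $\theta(|Z|-k)/2\ge\theta|Z|/4$.

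Some flow therefore has value at least $\theta|Z|/(4b)$. In that flow, at least $|Z|/(8b)$ vertices receive at least $\theta':=\theta/(8b)$. Remove these vertices from $Z$. Using (F3), record each flow path ending at a removed vertex as a weighted arc between its ends. The loop has $O(b^2)$ iterations, so the recorded arcs entering any set $S$ weigh $O(b^2)\partial_Y(S)$.

Now visit the removed vertices in order of removal. The \emph{load} of $v$ is $\nu'(v)$ plus whatever has been passed to $v$. If the load exceeds $\theta'$, put $v$ in $X$. Otherwise pass the load to the tails of the recorded arcs into $v$, within their weights. Those tails were removed later than $v$ or not at all. Finally add the remaining set $Z$ to $X$. Then $|X|\le\nu'(V)/\theta'+2k$. The passed amounts form a flow on the recorded arcs that meets $\nu'$ from $X$, which gives the claimed inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hubs}]
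If $\nu(V)\le\lambda$, return $\emptyset$. Otherwise replace the capacities by $\bar c:=\lfloor2m\min(c,\lambda)/\lambda\rfloor$, and let $\bar f$ be the new cut function. Then $\bar c\le2m$ and $m\le\bar f(S)\le(2m/\lambda)f(S)$ for nonempty $S$. So the standing assumption holds, and we build the levels by Lemma~\ref{lem:levels}.

For an integer demand $\bar\nu$, apply Lemma~\ref{lem:push} with $U=V$ and $i=\ell$, followed by Lemma~\ref{lem:gather}. This yields $X$ with $|X|=O(\log m)\,\bar\nu(V)/m$. For nonempty $S\subseteq V\setminus X$,
\[
 \bar\nu(S)\le\nu'(S)+3\tau+2\ell\bar f(S)\le\Gamma_0\bar f(S),
\]
where $\Gamma_0=\log^{O(1)}m$ is an integer that does not depend on $\bar\nu$. Choose $\bar\nu:=\lceil2m\Gamma_0\nu/\lambda\rceil$. Then $\nu(S)\le f(S)$ for $S\subseteq V\setminus X$. Moreover $\bar\nu(V)\le3m\Gamma_0\nu(V)/\lambda$, which gives the bound on $|X|$.
\end{proof}

\section{Exact cuts from hubs}\label{sec:exact}
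Let $\lambda$ be a positive integer. The goal of this section is the following lemma. We prove Theorem~\ref{thm:dir} along the way.

\begin{lemma}\label{lem:subpartition}
Given a $(\lambda/2)$-connected rooted network, we can find at cost $\tO(m)$ a subpartition $\cP$ of $V$ that maximizes $\sum_{P\in\cP}(\lambda-f(P))$.
\end{lemma}

We first confine the cuts of capacity below $\lambda$ to regions of near-linear total volume.

\begin{lemma}\label{lem:regions}
Given a $(\lambda/2)$-connected rooted network, we can find at cost $\tO(m)$ an ordering $v_1,\dots,v_n$ of $V$ and sets $R_1,\dots,R_n\subseteq V$ with $\sum_i\vol(R_i)=\tO(m)$ such that the following holds. If $v_i\in S\subseteq\{v_1,\dots,v_i\}$ and $f(S)<\lambda$, then
\[
 v_i\in R_i,\qquad f(R_i)\le f(S),\qquad f(S\cap R_i)\le f(S).
\]
\end{lemma}

\begin{proof}
Let $J:=\lceil\log_2m\rceil+1$, $X_0:=V$ and $X_J:=\emptyset$. For $0<j<J$, obtain $X_j$ from Theorem~\ref{thm:hubs} with the demand $\nu(v)=\lambda2^{-j}\vol(\{v\})$. Then $|X_j|\le2\Gamma m/2^j$ for all $j$.

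The \emph{rank} of $v$ is the largest $j$ with $v\in X_j$. Order $V$ by nondecreasing rank, and let $V_j$ be the set of vertices of rank at most $j$. Since $V_j$ avoids $X_{j+1}$,
\begin{equation}\label{eq:cond}
 \vol(S)\le2^{j+1}f(S)/\lambda\qquad\text{for all }S\subseteq V_j.
\end{equation}
For $j=J-1$ this follows directly from $(\lambda/2)$-connectivity.

For a set $A$ of vertices of rank $j$, let $R(A)$ be the minimal minimizer of $f(S)-\lambda|S\cap A|$ over $S\subseteq V_j$. Comparison with $S=\emptyset$ gives $f(R(A))\le\lambda|A|$. So $\vol(R(A))\le2^{j+1}|A|$ by \eqref{eq:cond}. By (F1), $A'\subseteq A$ implies $R(A')\subseteq R(A)$.

Start with the set $A$ of all vertices of rank $j$ and compute $R(A)$. Split $A$ into halves, compute their sets $R(\cdot)$ inside $R(A)$, and recurse down to singletons. Each of the $O(\log n)$ depths has cost $O(m+2^j|X_j|)=O(\Gamma m)$. Set $R_i:=R(\{v_i\})$. Summing over $j$ gives the bounds on cost and volume.

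Let $S$ be as in the statement, and let $j$ be the rank of $v_i$. Then $S\subseteq V_j$, and the minimum defining $R_i$ is negative. Hence $v_i\in R_i$, and $R_i$ minimizes $f$ among the subsets of $V_j$ that contain $v_i$. This gives $f(R_i)\le f(S)$ and $f(R_i)\le f(S\cup R_i)$. By submodularity, the second inequality implies $f(S\cap R_i)\le f(S)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:subpartition}]
Apply Lemma~\ref{lem:regions} and start with the vector $y=0$. For each $i=1,\dots,n$ with $v_i\in R_i$, use (F1) to minimize $f(S)+y(S)$ subject to $v_i\in S\subseteq R_i\cap\{v_1,\dots,v_i\}$. If the minimum is below $\lambda$, raise $y(v_i)$ until it equals $\lambda$, and record the minimizer. The total cost is $\tO(m)$.

After step $i$, every $S$ with $v_i\in S\subseteq\{v_1,\dots,v_i\}$ satisfies $f(S)+y(S)\ge\lambda$. This is clear if $f(S)\ge\lambda$. Otherwise $S\cap R_i$ was a candidate in step $i$, and its value of $f+y$ is no larger. So at the end, $f+y\ge\lambda$ on all nonempty sets.

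Call a nonempty set \emph{tight} if equality holds. Recorded sets stay tight, because later increases take place outside them. By submodularity, two intersecting tight sets have a tight union. Merging intersecting recorded sets thus gives a subpartition $\cP$ of tight sets that covers the support of $y$. Every subpartition $\cQ$ satisfies
\[
 \sum_{Q\in\cQ}(\lambda-f(Q))\le y(V)=\sum_{P\in\cP}(\lambda-f(P)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dir}]
Fix any vertex as the root. A global minimum cut is a nonempty set that avoids the root and minimizes $f$, either in the graph or in its reverse. So it suffices to find such a set in a rooted network. Let $\lambda^*$ be its capacity. If some vertex is unreachable from the root, a graph search finds a cut of capacity zero.

Otherwise let $b$ be the largest number such that all vertices are reachable along arcs of capacity at least $b$. Binary search over the arcs finds $b$, and $b\le\lambda^*\le mb$. Apply Lemma~\ref{lem:regions} with $\lambda=2b,4b,\dots$ in turn. If $\lambda^*<\lambda$, some nonempty $R_i$ has $f(R_i)=\lambda^*$. So if some nonempty $R_i$ has $f(R_i)<\lambda$, we return the best one. If none does, the network is $\lambda$-connected, which is the hypothesis of the next call. There are $O(\log m)$ calls.
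\end{proof}

\section{Algorithm for the Lagrangian Problem}\label{sec:lag}
We now prove Theorem~\ref{thm:lag}. We use the uniqueness of the finest optimum, which is proved independently in Lemma~\ref{lem:nest}.

Write $\lambda=a/q$ with integers $a\ge0$ and $q\ge1$. All objective values are multiples of $1/q$. Increasing $\lambda$ by $1/(2qn)$ changes each of them by less than $1/q$ and breaks ties in favor of more parts. After this change, the partition we seek is the only optimum.

Next, reduce every capacity above $\lambda n$ to $\lambda n$. Both before and after this change, a partition crossed by such a hyperedge has positive objective, while $\{V\}$ has objective zero. So the unique optimum is unchanged. Finally, scale $c$ and $\lambda$ so that $c$ is integral and $t_0:=\lambda/n$ is a positive multiple of $8$.

Contracting a vertex set replaces it by one vertex and deletes the hyperedges inside it. We maintain a contraction $H$ of $G$ in which no contracted set is split by the optimum. We also maintain integer \emph{budgets} $b(v)\le\lambda(1+np)$ on the vertices of $H$ such that
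\begin{equation}\label{eq:slack}
 F(S):=b(S)-c(E_H[S])\ge\lambda\qquad\text{for all nonempty }S\subseteq V(H).
\end{equation}
The function $F$ is submodular. Initially $H=G$ and $b(v)=\lambda+\sum_{e\ni v}c_e$.

Let $A:=\{v:b(v)>\lambda\}$ be the set of \emph{active} vertices. If $A$ is empty, then \eqref{eq:slack} says that $c(E_H[S])\le\lambda(|S|-1)$ for all nonempty $S$. The singleton partition of $H$ is then optimal, and we are done. We need two lemmas to reach this state.

\begin{lemma}\label{lem:network}
Let $F_1(S)=b_1(S)-c(E_H[S])$, where $b_1$ is integral and $F_1(S)\ge\lambda/2$ for all nonempty $S$. At cost $\tO(p)$ we can find a subpartition maximizing $\sum_P(\lambda-F_1(P))$. For any integer vector $x$, we can find the minimal minimizer of $F_1-x$ at cost $O(p)$.
\end{lemma}

\begin{proof}
Since $F_1\ge0$, Hall's condition holds for distributing each capacity $c_e$ among the vertices of $e$ so that each $v$ receives at most $b_1(v)$. One maximum flow finds such integral shares $a(e,v)$.

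Build a rooted network with a node for each vertex and each hyperedge of $H$. For $v\in e$, add an arc $e\to v$ of capacity $a(e,v)$ and an arc $v\to e$ of capacity $c_e+\lambda$. Also add an arc $r\to v$ of capacity $b_1(v)-\sum_ea(e,v)$. If a node set $\hat S$ has $S=\hat S\cap V(H)$, then
\[
 f(\hat S)\ \ge\ b_1(S)-\sum_{e\in\hat S}c_e+\sum_{e\in\hat S,\ e\not\subseteq S}(c_e+\lambda)\ \ge\ F_1(S).
\]
Equality holds for $\hat S=S\cup E_H[S]$, and disjoint nonempty sets $S$ have disjoint extensions of this form. A nonempty node set with $S=\emptyset$ has $f(\hat S)\ge\lambda$.

So the network is $(\lambda/2)$-connected, and the two subpartition problems have the same optimum value. Apply Lemma~\ref{lem:subpartition}, intersect the parts with $V(H)$, and discard empty sets. For the second claim, intersect the minimal minimizer from (F1) with $V(H)$.
\end{proof}

\begin{lemma}\label{lem:fair}
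Under \eqref{eq:slack}, we can find at cost $\tO(p)$ a vector $w$ of even integers, zero outside $A$, such that:
\begin{enumerate}
\item[(a)] $w(v)\ge t_0$ for all $v\in A$, and $w(S)\le F(S)$ for all $S$;
\item[(b)] if $u\ge0$ is zero outside $A$ and $u(S)\le F(S)$ for all $S$, then $\sum_{v\in A}u(v)/w(v)\le\frac54|A|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $t_{i+1}:=t_i+2\lfloor t_i/8\rfloor$, so that $\frac98t_i\le t_{i+1}\le\frac54t_i$. Stop at the first $s$ for which $t_s$ exceeds all budgets. Then $s=O(\log p)$. Let $Q_i$ be the minimal minimizer of $F(S)-t_i|S\cap A|$, computed by Lemma~\ref{lem:network}. By (F1), these sets increase with $i$. We have $Q_0=\emptyset$ by \eqref{eq:slack}. We have $A\subseteq Q_s$, because adding $v$ to a set raises $F$ by at most $b(v)$. Set $w(v):=t_i$ for $v\in A\cap(Q_{i+1}\setminus Q_i)$.

Fix $S$ and write $S_i:=S\cap Q_i$. Submodularity and the optimality of $Q_i$ give
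\[
 F(S_{i+1})-F(S_i)\ge F(Q_i\cup S_{i+1})-F(Q_i)\ge w(S_{i+1}\setminus S_i).
\]
Likewise $F(S)-F(S_s)\ge F(Q_s\cup S)-F(Q_s)\ge0$. Summing proves (a).

The optimality of $Q_{i+1}$ gives $F(Q_{i+1})-F(Q_i)\le\frac54w(Q_{i+1}\setminus Q_i)$. Hence $u(Q_i)\le F(Q_i)\le\frac54w(Q_i)$ for all $i$. On $A$, the function $1/w$ is a nonnegative combination of the indicator functions of the sets $Q_i$. Taking this combination of the inequalities proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lag}]
\emph{The algorithm.} While $A\ne\emptyset$, perform the following round. Compute $w$ by Lemma~\ref{lem:fair}, and set $F_1:=F-w/2\ge F/2$. By Lemma~\ref{lem:network}, find a subpartition $\cP$ maximizing $\sum_P(\lambda-F_1(P))$. Contract each $P\in\cP$, including any singleton part, to a vertex of budget $\lambda$. Lower the budget of every other vertex $v$ by $w(v)/2$. A round has cost $\tO(p)$. Primes will denote the objects of the next round.

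\emph{Correctness.} A nonempty vertex set of the new hypergraph corresponds to a set $S\subseteq V(H)$ that splits no part of $\cP$. Its new value is
\begin{equation}\label{eq:newF}
 F'(S)=F_1(S)+\sum_{P\in\cP:\,P\subseteq S}(\lambda-F_1(P)).
\end{equation}
Replacing the parts inside $S$ by $S$ itself cannot improve $\cP$. So $F'(S)\ge\lambda$, and \eqref{eq:slack} is preserved.

Suppose that the optimum partition of $H$ splits some $P\in\cP$ into a family $\cQ$ with $|\cQ|\ge2$. Replacing $P$ by $\cQ$ cannot improve $\cP$, which means that
\[
 \lambda(|\cQ|-1)\le c(E_H[P])-\sum_{Q\in\cQ}c(E_H[Q]).
\]
Merging the parts of the optimum that meet $P$ therefore does not increase the objective. This contradicts uniqueness, so the contractions are safe.

\emph{The number of rounds.} Let $B:=\bigcup_{P\in\cP}P$. The next active set satisfies $A'\subseteq A\setminus B$. Define $u:=w/2+w'$ on $A'$, and $u:=0$ elsewhere. We claim that $u(Q)\le F(Q)$ for every $Q\subseteq V(H)$.

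Let $\bar Q$ be the union of $Q$ and all parts of $\cP$ that meet $Q$. Add these parts to $Q$ one at a time. By submodularity and \eqref{eq:slack}, adding $P$ raises $F$ by at most $F(P)-\lambda$. Together with \eqref{eq:newF}, this gives
\[
 w'(Q\cap A')\le F'(\bar Q)
 =F(\bar Q)-\tfrac12w(Q\setminus B)-\sum_{P\subseteq\bar Q}(F(P)-\lambda)
 \le F(Q)-\tfrac12w(Q\setminus B).
\]
The claim follows. By Lemma~\ref{lem:fair}(b), $\sum_{v\in A'}w'(v)/w(v)\le\frac54|A|-\frac12|A'|$.

Consider the potential $\Psi:=\sum_{v\in A}\bigl(2+\ln(w(v)/t_0)\bigr)$. Every term is at least $2$. Using $\ln x\le x-1$,
\[
 \Psi'-\Psi\le-2(|A|-|A'|)+\tfrac54|A|-\tfrac32|A'|\le-\tfrac14|A|.
\]
Since $w(v)\le b(v)\le t_0n(1+np)$, we have $\Psi=O(\log p)\,|A|$. Each round therefore multiplies $\Psi$ by at most $1-\Omega(1/\log p)$. After $O(\log^2p)$ rounds we have $\Psi<2$, so $A=\emptyset$. We return the sets of original vertices represented by the vertices of $H$.
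\end{proof}

\section{Fast canonical cut hierarchy}\label{sec:cch}
It remains to deduce Theorem~\ref{thm:cch}. We follow the recursion of \cite{CS26} and check that it applies to hypergraphs. For a partition $\cP$, let $G/\cP$ be obtained by contracting every part.

\subsection{Properties of the Lagrangian optima}
The first lemma is classical \cite{Nar91}.

\begin{lemma}\label{lem:nest}
For each $\lambda\ge0$, one optimum $\Pi_G(\lambda)$ refines all optima for all parameters in $[0,\lambda]$. Moreover, let $\cP=\Pi_G(t)$. For $0\le\lambda\le t$, the partition $\Pi_G(\lambda)$ is obtained from $\Pi_{G/\cP}(\lambda)$ by undoing the contractions. For $\lambda\ge t$, it equals $\bigcup_{B\in\cP}\Pi_{G[B]}(\lambda)$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be optimal at $x$ and let $\mathcal B$ be optimal at $y\ge x\ge0$. Let $\mathcal M$ be their coarsest common refinement and $\mathcal J$ their finest common coarsening. Then $\delta(\mathcal M)=\delta(\mathcal A)\cup\delta(\mathcal B)$ and $\delta(\mathcal J)\subseteq\delta(\mathcal A)\cap\delta(\mathcal B)$. The bipartite intersection graph of $\mathcal A$ and $\mathcal B$ has $|\mathcal M|$ edges and $|\mathcal J|$ components, so $|\mathcal M|+|\mathcal J|\ge|\mathcal A|+|\mathcal B|$. Since also $|\mathcal M|\ge|\mathcal B|$,
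\[
 \Phi_{G,x}(\mathcal J)+\Phi_{G,y}(\mathcal M)\le\Phi_{G,x}(\mathcal A)+\Phi_{G,y}(\mathcal B).
\]
So $\mathcal M$ is optimal at $y$. If $\mathcal B$ has the most parts among the optima at $y$, then $\mathcal M=\mathcal B$, and $\mathcal B$ refines $\mathcal A$. This proves the first claim.

For $\lambda\le t$, the finest optimum is therefore a coarsening of $\cP$. Coarsenings of $\cP$ have the same objective in $G$ and in $G/\cP$. For $\lambda\ge t$, the finest optimum is a refinement of $\cP$. The objective of a refinement is $\Phi_{G,\lambda}(\cP)$ plus the sum of its objectives in the hypergraphs $G[B]$, and these terms can be minimized separately.
\end{proof}

\begin{lemma}\label{lem:splice}
Labels strictly increase down the hierarchy of $G$, and $\Pi_G(\lambda)$ is obtained by expanding all nodes of label at most $\lambda$. If $\cP=\Pi_G(t)$, then the hierarchy of $G$ is that of $G/\cP$ with each leaf $B$ replaced by the hierarchy of $G[B]$.
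\end{lemma}

\begin{proof}
For $\lambda<\beta(G)$, the only optimum is $\{V\}$. At $\lambda=\beta(G)$, the other optima are exactly the minimizers in the definition of strength. So $\Pi_G(\beta(G))$ consists of the children of the root. By Lemma~\ref{lem:nest}, each child $B$ has $\Pi_{G[B]}(\beta(G))=\{B\}$, and hence $\beta(G[B])>\beta(G)$ if $|B|\ge2$. The first sentence follows by induction, again using Lemma~\ref{lem:nest}. In particular, the hierarchy and the map $\lambda\mapsto\Pi_G(\lambda)$ determine each other.

Now cut the hierarchy off at the parts of $\cP$. The subtree below a part $B$ is the hierarchy of $G[B]$ by definition. By Lemma~\ref{lem:nest}, the upper tree yields the partitions $\Pi_{G/\cP}(\lambda)$ for all $\lambda$. So it is the hierarchy of $G/\cP$.
\end{proof}

\subsection{Algorithm}
A recursive call receives a hypergraph $H$ and an interval $[s,t]$ such that
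\begin{equation}\label{eq:inv}
 \Pi_H(s)=\{V(H)\}\quad\text{and}\quad\Pi_H(t)\text{ is the singleton partition.}
\end{equation}
It proceeds as follows.
\begin{enumerate}
\item If $H$ has one vertex, return a leaf.
\item If $t-s<1/(n-1)^2$, return a root with label $c(E(H))/(|V(H)|-1)$ whose children are the vertices of $H$.
\item Otherwise compute $\cP:=\Pi_H(\mu)$ for $\mu:=(s+t)/2$ by Theorem~\ref{thm:lag}. Recurse on $H/\cP$ with $[s,\mu]$, and on each $H[B]$, for $B\in\cP$, with $[\mu,t]$. Combine the results as in Lemma~\ref{lem:splice}.
\end{enumerate}
We make one initial call for each connected component of $G$, with the interval $[0,W+1]$. If there are several components, we join their hierarchies under a root with label zero.

\subsection{Correctness and Runtime}
\begin{proof}[Proof of Theorem~\ref{thm:cch}]
The initial calls satisfy \eqref{eq:inv}. Indeed, a connected hypergraph has positive strength, and at parameter $W+1$ every partition is improved by splitting a nonsingleton part. Lemma~\ref{lem:nest} shows that step 3 preserves \eqref{eq:inv}.

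In step 2, Lemma~\ref{lem:splice} places all labels of the hierarchy of $H$ in $(s,t]$. Labels are fractions with denominator at most $n-1$, so distinct labels differ by at least $1/(n-1)^2$. Thus all labels are equal. Since labels strictly increase downwards, the root is the only internal node, and step 2 is correct. Correctness of step 3 follows from Lemma~\ref{lem:splice} by induction.

The interval is halved at each depth, so step 3 occurs at no more than $L$ depths. Each hyperedge of $H$ passes to exactly one recursive call, and its size does not grow. The quantities $|V(\cdot)|-1$ of the recursive calls sum to $|V(H)|-1$. Hence the hypergraphs with at least two vertices at one depth have total size $O(p)$. By Theorem~\ref{thm:lag}, the total cost is $\tO(pL)$.

Every parameter $\mu$ has numerator and denominator at most $(W+1)2^L$. So all flow capacities are $(p(W+1))^{O(1)}$. If $W$ is polynomial in $p$, then $L=O(\log p)$ and all numbers have $O(\log p)$ bits. The algorithm of \cite{BCK23} then solves all the flow instances in $p^{1+o(1)}$ total time.
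\end{proof}

\end{document}
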